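\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amsthm,amssymb,mathrsfs,times,enumitem}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\V}{\mathscr{V}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\aone}{\mathbb{A}^1}
\newcommand{\gm}{\mathbb{G}_m}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\lp}{[t^{\pm1}]}
\newcommand{\ls}{(\!(t)\!)}
\newcommand{\ps}{[\![t]\!]}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{thmintro}{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

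\begin{document}
\title{{\bf Vector bundles on punctured formal discs:\\ algebraization and specialization}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that if $R$ is a regular ring containing a field, then every vector bundle over $R\ls$ comes from a vector bundle over $R\lp$ that is unique up to isomorphism. We deduce that, for smooth affine families in equal characteristic, the specialization homomorphism on $K_0$ lifts to isomorphism classes of vector bundles of each rank. As an application, algebraizability of topological vector bundles is preserved under specialization.
\end{abstract}

\begin{footnotesize}
\setcounter{tocdepth}{1}
\tableofcontents
\end{footnotesize}

\section{Introduction}
A recurring principle in geometry says that an object on a small punctured disc should extend, in a preferred way, to the punctured line. Instances include the canonical extensions of N.~Katz and O.~Gabber for \'etale covers \cite{Katz} and the comparison theorem of V.~Chernousov, P.~Gille and A.~Pianzola for torsors \cite{CGP}. Such an extension can be evaluated at $t=1$, so it assigns a limit to an object that has no value at $t=0$. This paper establishes the principle, with parameters, for vector bundles on affine schemes.

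For a commutative ring $A$, let $\V_r(A)$ be the set of isomorphism classes of projective $A$-modules of rank $r$; we use the same notation for affine schemes. The problem is to decide whether the completion map
\begin{equation}\label{eqn:completion}
\V_r(R\lp)\longrightarrow \V_r(R\ls)
\end{equation}
is bijective. We answer this for regular rings containing a field, with no condition on the rank or the dimension.

\begin{thmintro}[See Theorem \ref{thm:comparison}]\label{intro:main}
If $R$ is a regular ring containing a field, then \eqref{eqn:completion} is a bijection for every $r\geq 0$.
\end{thmintro}

The same conclusion holds for every regular ring whose local rings satisfy the Bass--Quillen conjecture. Some hypothesis of this kind is necessary, because for a local ring $R$ the injectivity of \eqref{eqn:completion} forces all projective $R[t]$-modules of rank $r$ to be free (Remark \ref{rem:sharp}). Note that a bundle over $R\ls$ need not extend to $R\ps$, even when $R$ is a smooth complex algebra (Remark \ref{rem:swan}). Nevertheless, Theorem \ref{intro:main} gives it a well-defined limit.

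\begin{thmintro}[See Theorem \ref{thm:specialization}]\label{intro:sp}
Let $O$ be a discrete valuation ring containing a field, with fraction field $K$, residue field $k$ and a chosen uniformizer. For smooth affine $O$-schemes $X$ there are maps
\[
\mathrm{sp}\colon \V_r(X_K)\longrightarrow \V_r(X_k),
\]
natural in $X$ and compatible with direct sums, tensor products and duals, such that $\mathrm{sp}(E_K)=E_k$ for every rank $r$ vector bundle $E$ on $X$.
\end{thmintro}

Several special cases of Theorem \ref{intro:main} were known. For $r=1$ it follows from Gabber's formula for $\operatorname{Pic}(R\ls)$, which A.~Bouthier and K.~\v{C}esnavi\v{c}ius extended to tori \cite{BC}. The corresponding statement for $K_0$ follows from the localization sequence; see V.~Drinfeld \cite{Drinfeld} for a study of projective $R\ls$-modules from this point of view. For local $R$, the freeness of projective $R\ls$-modules is a case of a question of D.~Quillen, treated in equal characteristic by S.M.~Bhatwadekar--R.A.~Rao and D.~Popescu \cite{BR,PopescuQ}. Finally, the affine Horrocks theorem shows that only the free module has free completion; see \cite{Cesnavicius} for the analogous factorization of loops in isotropic reductive groups. To our knowledge, neither injectivity nor surjectivity of \eqref{eqn:completion} was known for a general smooth algebra in ranks $2\leq r\leq\dim R$.

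The proof has a global part and a local part. The global part, Theorem \ref{thm:locallytrivial}, holds over any ring and concerns modules that are free Zariski locally on $\Spec R$. To algebraize such a module on a union of two open sets, one must approximate a formal isomorphism on their intersection, where the modules involved are no longer free. We prove the required approximation theorem by a second induction on open covers. Two local approximations differ by a matrix $\gamma(t)$ close to the identity, and the path $\gamma(\lambda t)$ stays equally close. Quillen's dilation argument \cite{Quillen} then factors $\gamma$ with no loss of $t$-adic precision.

The local part, Theorem \ref{thm:local}, also holds over any ring. It says that every projective $R\ls$-module comes from $R[t^{-1}]$ locally for the Nisnevich topology on $\Spec R$. We deduce it from the stable statement by a lifting argument that goes back to G.~Horrocks and M.~Roitman \cite{Horrocks,Roitman}.

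We give two further applications. Together with the representability theorem of A.~Asok, M.~Hoyois and M.~Wendt \cite{AHW}, Theorem \ref{intro:main} classifies bundles over $R\ls$ by $\aone$-homotopy classes of maps (Corollary \ref{cor:rep}). It also bears on the question of which topological bundles on a smooth complex affine variety are algebraic. In a smooth affine family over a curve, a topological bundle that is algebraizable on uncountably many fibers is algebraizable on all of them (Theorem \ref{thm:algebraizable}). Specialization of cycles does not suffice for this, since algebraicity of the Chern classes does not imply algebraizability \cite{AFH}.

Two questions are left open. We do not prove that \eqref{eqn:completion} is surjective for an arbitrary singular ring, where we obtain only the local statement above. Nor do we construct a specialization map in mixed characteristic.

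\subsubsection*{Overview of sections}
Section \ref{s:global} contains the approximation theorem and uses only commutative algebra. Section \ref{s:local} gives the local structure theorem, for which some lower $K$-theory is needed, and completes the proof of Theorem \ref{intro:main}. Section \ref{s:applications} contains the applications.

\subsubsection*{Preliminaries/Notation}
Rings are commutative, regular rings are Noetherian, and projective modules are finitely generated of constant rank. The case of rank $0$ is trivial, and we assume throughout the proofs that the rank is positive. If $P$ is an $R\lp$-module, we put $\widehat P=P\otimes_{R\lp}R\ls$. If $Q$ is an $R\ls$-module and $S$ is an $R$-algebra, we put $Q_S=Q\otimes_{R\ls}S\ls$. For $a\in R$ we abbreviate $Q_{R_a}$ to $Q_a$. Thus $Q_a$ is a module over $R_a\ls$, and not the ordinary localization of $Q$.

We use the following classical results. The first three hold for any ring $R$.
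\begin{itemize}[noitemsep,topsep=1pt]
\item[(H)] A projective $R[t]$-module that becomes free after inverting a monic polynomial is free \cite[Theorem 3]{Quillen}, \cite[V.2]{Lam}.
\item[(Q)] A projective $R[t]$-module that is free over $R_\p[t]$ for every prime $\p$ is extended from $R$ \cite[Theorem 1]{Quillen}.
\item[(BL)] Projective $R[t]$-modules are equivalent to triples consisting of a projective $R\lp$-module, a projective $R\ps$-module and an isomorphism between their extensions to $R\ls$ \cite{BL}.
\item[(LP)] If $R$ is a regular ring containing a field, then $\V_r(R)\to\V_r(R[t])$ is bijective \cite{Lindel,Popescu}; see also \cite[Theorem 5.2.1]{AHW}.
\end{itemize}

\section{Algebraization of locally trivial modules}\label{s:global}
In this section $R$ is an arbitrary ring. The main result is Theorem \ref{thm:locallytrivial}, and the main step is the approximation statement in Proposition \ref{prop:approx}. We first record how homomorphisms over $R\ls$ patch, and then treat free modules and determinants.

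\subsection{Patching over Laurent series rings}
Let $Q$ and $Q'$ be projective $R\ls$-modules, presented as the images of idempotent matrices $e$ and $e'$. For an $R$-algebra $S$, the elements of $\Hom(Q_S,Q'_S)$ are the matrices $x$ over $S\ls$ with $e'xe=x$. Let $F^n=F^n(S)$ be the set of those whose entries lie in $t^nS\ps$. This filtration is exhaustive, separated and complete, and $F^m\circ F^n\subset F^{m+n}$. Changing the presentations shifts it by a bounded amount, so the topology it defines is intrinsic. Composition, inversion and determinants are continuous. When $Q=Q'$ and $n\geq1$, the set $1+F^n$ is a group.

\begin{lem}\label{lem:patching}
Suppose $a,b\in R$ generate the unit ideal.
\begin{enumerate}[noitemsep,topsep=1pt]
\item[(i)] Homomorphisms $Q_a\to Q'_a$ and $Q_b\to Q'_b$ that agree on $Q_{ab}$ come from a unique homomorphism $Q\to Q'$. It lies in $F^n$, or is an isomorphism, if both restrictions have that property.
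\item[(ii)] Every $\epsilon\in 1+F^1\End(Q_{ab})$ can be written as $\epsilon_b^{-1}\epsilon_a$ with $\epsilon_a\in1+F^1\End(Q_a)$ and $\epsilon_b\in1+F^1\End(Q_b)$.
\end{enumerate}
\end{lem}

\begin{proof}
Put $H_n(S)=\Hom(Q_S,Q'_S)/F^n$, and choose $c$ so that $t^ce$ and $t^ce'$ have entries in $R\ps$. Then $H_n(S)$ is the image of the map $x\mapsto e'xe$ from matrices over $S\ls/t^{n+2c}S\ps$ to matrices over $S\ls/t^nS\ps$. This map is obtained from the one for $R$ by applying $S\otimes_R-$. Hence $H_n$ commutes with localization in $R$, and
\[
0\longrightarrow H_n(R)\longrightarrow H_n(R_a)\oplus H_n(R_b)\longrightarrow H_n(R_{ab})\longrightarrow0
\]
is exact. Taking the limit over $n$ gives (i); for isomorphisms, patch the inverses as well.

The same sequence is exact with $H_n$ replaced by $F^n/F^{n+1}=\ker(H_{n+1}\to H_n)$. So if $\epsilon\in1+F^n$ with $n\geq1$, we can write $\epsilon-1\equiv x_a-x_b$ modulo $F^{n+1}$, with $x_a\in F^n(R_a)$ and $x_b\in F^n(R_b)$. Then $(1+x_b)\epsilon(1+x_a)^{-1}\in1+F^{n+1}$. Iterating produces two convergent products, which proves (ii).
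\end{proof}

\begin{defn}
A projective module $M$ over $R\lp$ or over $R\ls$ is \emph{locally trivial} if there are $a_1,\dots,a_\ell\in R$, generating the unit ideal, such that every $M_{a_i}$ is free.
\end{defn}

\subsection{Free modules and determinants}
The next lemma is a standard consequence of the affine Horrocks theorem.

\begin{lem}\label{lem:dense}
The group $\SL_r(R\lp)$ is dense in $\SL_r(R\ls)$.
\end{lem}

\begin{proof}
Let $g\in\SL_r(R\ls)$. Use (BL) to glue $R\lp^r$ and $R\ps^r$ along $g$. The resulting $R[t]$-module is free by (H), so $g=g_1g_2$ with $g_1\in\GL_r(R\lp)$ and $g_2\in\GL_r(R\ps)$. Both $\det g_2=(\det g_1)^{-1}$ and its inverse lie in $R\lp\cap R\ps=R[t]$. Moving a diagonal matrix and then a constant matrix from one factor to the other, we may assume that $\det g_2=1$ and $g_2\equiv1\bmod t$. Since $t$ lies in the Jacobson radical of $R\ps$, the matrix $g_2$ is a product of elementary matrices. Truncating their entries gives the required approximations.
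\end{proof}

Density fails for $\GL_1$, so determinants must be adjusted before we can approximate.

\begin{lem}\label{lem:det}
Let $P$ and $P'$ be locally trivial $R\lp$-modules.
\begin{enumerate}[noitemsep,topsep=1pt]
\item[(i)] If $\varphi\colon\widehat P\to\widehat{P'}$ is an isomorphism, then $\det\varphi=w\widehat\delta$ for some $w\in1+tR\ps$ and some isomorphism $\delta\colon\det P\to\det P'$.
\item[(ii)] Every $w\in1+tR\ps$ is the determinant of an automorphism of $\widehat P$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Put $L=\Hom(\det P,\det P')$. By (BL), gluing $L$ to $R\ps\cdot\det\varphi$ gives an invertible $R[t]$-module $L^+$. By (H) it is free locally on $\Spec R$, so by (Q) it is extended from $L^+/tL^+$. The latter is free on the class of $\det\varphi$. Take for $\delta$ a basis of $L^+$ lifting this class.

(ii) Let $a_1,\dots,a_\ell$ trivialize $P$. For large $N$ there are $\pi_i\in\End(P)$ with
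\[
\det(1+x\pi_i)=1+a_i^Nx\qquad\text{in }R\lp[x].
\]
Indeed, choose a projector of rank one on $P_{a_i}$ and lift $a_i^M$ times it to $\End(P)$. The identity, with exponent $M$, then holds up to an $a_i$-power torsion polynomial without constant term. Multiplying the lift by a further power of $a_i$ removes this error.

Suppose $w\equiv1+ct^n\bmod t^{n+1}$ with $n\geq 1$, and write $c=\sum c_ia_i^N$. The endomorphism $\prod_i(1+c_it^n\pi_i)$ has determinant $\prod_i(1+c_ia_i^Nt^n)$, which is congruent to $w$ modulo $t^{n+1}$. Divide $w$ by this determinant and repeat. The successive factors tend to $1$, so their product converges. Its determinant is the unit $w$, so it is an automorphism.
\end{proof}

\subsection{Approximation of isomorphisms}
The next two proofs are by induction on the number $\ell$ of elements in a trivializing family $a_1,\dots,a_\ell$, for all rings at once. For $\ell\geq2$ we put $b=a_\ell$ and choose $a\in(a_1,\dots,a_{\ell-1})$ with $(a,b)=R$. Then $a_1,\dots,a_{\ell-1}$ generate the unit ideal of $R_a$. This reduction to covers by two open sets is the one used in \cite[Proposition 2.1.3]{AHW}.

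\begin{prop}\label{prop:approx}
Let $P$ and $P'$ be locally trivial $R\lp$-modules and let $\delta\colon\det P\to\det P'$ be an isomorphism. Every isomorphism $\varphi\colon\widehat P\to\widehat{P'}$ with determinant $\widehat\delta$ is a limit of isomorphisms $P\to P'$ with determinant $\delta$.
\end{prop}

\begin{proof}
Choose a family $a_1,\dots,a_\ell$ trivializing both modules. If $\ell=1$, choose bases in which $\delta=1$ and apply Lemma \ref{lem:dense}. Otherwise take $a$ and $b$ as above. By induction there are isomorphisms $\theta_a\colon P_a\to P'_a$ and $\theta_b\colon P_b\to P'_b$, with determinant $\delta$, that are as close to $\varphi$ as we wish. Put $\gamma=\theta_b^{-1}\theta_a\in\SL(P_{ab})$.

Present $P$ by an idempotent matrix over $R\lp$, and let $\mathfrak f^n\subset\End(P)$ consist of the endomorphisms whose entries lie in $t^nR[t]$. This is an $R$-submodule, and its formation commutes with localization in $R$. Fix also a basis of $P_b$, and use it to identify $\End(P_{ab})$ with $M_r(R_{ab}\lp)$. There is a constant $c\geq0$ such that, for all $n$,
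\[
t^{n+c}M_r(R_{ab}[t])\subset\mathfrak f^n_{ab}.
\]

Fix $n\geq1$. Taking $\theta_a$ and $\theta_b$ close enough to $\varphi$, we may assume that $\gamma\in1+t^{n+c}M_r(R_{ab}[t])$. Let $\gamma(\lambda)$ be the matrix obtained from $\gamma$ by substituting $\lambda t$ for $t$. It has determinant $1$ and is congruent to $1$ modulo $t^{n+c}$. Moreover $\gamma(0)=1$ and $\gamma(1)=\gamma$. Therefore
\[
g(\lambda,\mu):=\gamma(\lambda+\mu)\gamma(\lambda)^{-1}\in1+\mu\,\mathfrak f^n_{ab}[\lambda,\mu].
\]

We now argue as in \cite[Lemma 1]{Quillen}. For large $N$, the element $g(\lambda,b^N\mu)$ lifts to some $g_a\in1+\mu\,\mathfrak f^n_a[\lambda,\mu]$. The polynomial $\det g_a-1$ is divisible by $\mu$ and is killed by a power of $b$. After increasing $N$ we may thus assume $\det g_a=1$. In the same way, for large $N$, the element $g(\lambda,a^N\mu)$ lifts to some $g_b\in1+\mu\,\mathfrak f^n_b[\lambda,\mu]$ of determinant $1$. Write $1=a^Nu+b^Nv$ and put
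\[
\alpha=g_a(0,v)\in\SL(P_a),\qquad \beta=g_b(b^Nv,u)\in\SL(P_b).
\]
On $P_{ab}$ we have $\alpha=\gamma(b^Nv)$ and $\beta=\gamma(1)\gamma(b^Nv)^{-1}$, so that $\beta\alpha=\gamma$. Hence $\theta_a\alpha^{-1}$ and $\theta_b\beta$ agree on $P_{ab}$, and they glue to an isomorphism $\theta\colon P\to P'$ with determinant $\delta$.

Both $\alpha^{-1}$ and $\beta$ lie in $1+F^n$. Letting $n$ tend to infinity and $\theta_a,\theta_b$ tend to $\varphi$, we see that $\theta$ tends to $\varphi$ over $R_a\ls$ and over $R_b\ls$. By Lemma \ref{lem:patching}(i), it tends to $\varphi$ over $R\ls$.
\end{proof}

\begin{thm}\label{thm:locallytrivial}
For any ring $R$, completion induces a bijection from isomorphism classes of locally trivial $R\lp$-modules to isomorphism classes of locally trivial $R\ls$-modules.
\end{thm}

\begin{proof}
Suppose $\widehat P\cong\widehat{P'}$. By Lemma \ref{lem:det} we can choose the isomorphism so that its determinant has the form $\widehat\delta$. Proposition \ref{prop:approx} then gives $P\cong P'$.

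For surjectivity, let $Q$ be trivialized by $a_1,\dots,a_\ell$. We may assume $\ell\geq2$, and we take $a$ and $b$ as before. By induction there are a locally trivial $R_a\lp$-module $P'$, a free $R_b\lp$-module $P''$, and isomorphisms
\[
\varphi_a\colon Q_a\longrightarrow\widehat{P'},\qquad\varphi_b\colon Q_b\longrightarrow\widehat{P''}.
\]
Consider $\psi=\varphi_b\varphi_a^{-1}$ over $R_{ab}\ls$. By Lemma \ref{lem:det}(i), $\det\psi=w\widehat\delta$ with $w\in1+tR_{ab}\ps$. Lemma \ref{lem:patching}(ii), applied to the free module of rank one, gives $w=w_b^{-1}w_a$. By Lemma \ref{lem:det}(ii) we can compose $\varphi_a$ and $\varphi_b$ with automorphisms of determinants $w_a$ and $w_b$. After doing so, $\det\psi=\widehat\delta$.

By Proposition \ref{prop:approx} there is an isomorphism $\theta\colon P'_b\to P''_a$ so close to $\psi$ that
\[
\epsilon:=\varphi_b^{-1}\widehat\theta\varphi_a\in1+F^1\End(Q_{ab}).
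\]
Let $P$ be the locally trivial $R\lp$-module obtained by gluing $P'$ and $P''$ along $\theta$. Write $\epsilon=\epsilon_b^{-1}\epsilon_a$ as in Lemma \ref{lem:patching}(ii). Then $\widehat\theta\varphi_a\epsilon_a^{-1}=\varphi_b\epsilon_b^{-1}$. By Lemma \ref{lem:patching}(i), the maps $\varphi_a\epsilon_a^{-1}$ and $\varphi_b\epsilon_b^{-1}$ glue to an isomorphism $Q\cong\widehat P$.
\end{proof}

\section{Local structure of modules over Laurent series rings}\label{s:local}
In this section we describe an arbitrary projective $R\ls$-module locally on $\Spec R$. The description is first obtained after adding a free module, and Lemma \ref{lem:split} removes the free summands one at a time. The result is Theorem \ref{thm:local}. Combined with Theorem \ref{thm:locallytrivial}, it gives Theorem \ref{thm:comparison}. Throughout, we put $s=t^{-1}$ and regard $R[s]$ as a subring of $R\ls$.

\subsection{Splitting off a free summand}
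The second half of the following proof is the argument of Horrocks and Roitman mentioned in the introduction.

\begin{lem}\label{lem:split}
Let $P$ be a projective $R[s]$-module of rank at least $2$, and suppose that
\[
P\otimes_{R[s]}R\ls\cong Q\oplus R\ls.
\]
For every prime $\p\subset R$ there are $a\notin\p$ and a projective $R_a[s]$-module $P'$ with $P'\otimes_{R_a[s]}R_a\ls\cong Q_a$.
\end{lem}

\begin{proof}
Let $\sigma$ generate the free summand, and let $\rho$ be a linear form with $\rho(\sigma)=1$. Approximating $\rho$ by an element of $P^\vee[1/s]$ and multiplying by a power of $s$, we find $\rho'\in P^\vee$ such that $\rho'(\sigma)$ is a unit of $R\ls$. The kernel of $\rho'$ on $P\otimes R\ls$ is then isomorphic to $Q$. Next, approximate $\rho'(\sigma)^{-1}\sigma$ by an element of $P[1/s]$ and multiply by a power of $s$. This gives $p\in P$ such that $f=\rho'(p)$ is a monic polynomial in $s$.

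Let $\kappa$ be the residue field at $\p$. The $\kappa[s]$-module $P\otimes_R\kappa$ is free, and $\rho'$ is nonzero on it. Choose a basis $e_1,e_2,\dots$ with $\rho'(e_1)\neq0$. For large $j$, the element $\bar v=e_2+s^je_1$ is unimodular and $\rho'(\bar v)$ has degree $D>\deg f$. Lift $\bar v$ to $v_0\in P_\p$. We can write $\rho'(v_0)=g+h$, where $g$ has degree $D$ and invertible leading coefficient, and $h\in\p R_\p[s]$. Division by $f$ gives $h=qf+h'$ with $q\in\p R_\p[s]$ and $\deg h'<\deg f$.

The element $v=v_0-qp$ still lifts $\bar v$, and $\rho'(v)=g+h'$ has invertible leading coefficient. Let $I\subset R_\p[s]$ be the ideal of values of linear forms on $v$. Then $R_\p[s]/I$ is a finite $R_\p$-module that vanishes modulo $\p$, so it is zero. Thus $v$ is unimodular.

For a suitable $a\notin\p$, the element $v$ comes from a unimodular element of $P_a$ whose image under $\rho'$ has invertible leading coefficient. That image is a unit of $R_a\ls$. Hence $P'=P_a/R_a[s]v$ is projective, and its extension to $R_a\ls$ is isomorphic to the kernel of $\rho'$, that is, to $Q_a$.
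\end{proof}

We use three facts about lower $K$-theory, valid for any ring $R$.
\begin{itemize}[noitemsep,topsep=1pt]
\item[(K1)] For $i\leq0$, Bass's fundamental theorem \cite[III.3--4]{Kbook} gives a natural exact sequence
\[
0\to K_i(R)\to K_i(R[t])\oplus K_i(R[s])\to K_i(R\lp)\xrightarrow{\partial}K_{i-1}(R)\to0.
\]
In particular $K_i(R[t])\to K_i(R\lp)$ is injective.
\item[(K2)] Excision and localization along $t$ \cite[Theorems 7.1 and 7.4]{TT} give an exact sequence
\[
K_0(R\lp)\oplus K_0(R\ps)\to K_0(R\ls)\to K_{-1}(R[t])\to K_{-1}(R\lp)\oplus K_{-1}(R\ps).
\]
\item[(K3)] The functor $K_{-1}$ commutes with filtered colimits and vanishes on regular rings \cite[III.4]{Kbook}. It also vanishes on henselian local rings \cite[Theorem 3.7]{Drinfeld}.
\end{itemize}

\begin{thm}\label{thm:local}
Let $R$ be any ring, $\p\subset R$ a prime and $Q$ a projective $R\ls$-module. There is an \'etale $R$-algebra $S$, having a prime over $\p$ with the same residue field, such that $Q_S$ comes from a projective $S[t^{-1}]$-module. If $K_{-1}(R_\p)=0$, one can take $S=R_a$ with $a\notin\p$.
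\end{thm}

\begin{proof}
By (K1), the last map in (K2) is injective. Since $K_0(R\ps)=K_0(R)$, it follows that $[Q]$ is the image of some $\xi\in K_0(R\lp)$. By (K3), after replacing $R$ by an algebra $S$ of the allowed kind, we may assume $\partial\xi=0$. Then $\xi$ is a sum of classes from $R[t]$ and $R[s]$. A class from $R[t]$ becomes constant over $R\ps$, so $[Q]$ comes from $K_0(R[s])$. Thus
\[
Q\oplus R\ls^n\cong P\otimes_{R[s]}R\ls
\]
for some $n\geq 0$ and some projective $R[s]$-module $P$. Now apply Lemma \ref{lem:split} $n$ times.
\end{proof}

\subsection{The comparison theorem}

\begin{thm}\label{thm:comparison}
Let $R$ be a ring such that, for every prime $\p$, the group $K_{-1}(R_\p)$ vanishes and all projective $R_\p[t]$-modules are free. Then
\[
\V_r(R\lp)\longrightarrow\V_r(R\ls)
\]
is a bijection for every $r\geq0$. In particular, this holds for every regular ring containing a field.
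\end{thm}

\begin{proof}
By Theorem \ref{thm:locallytrivial}, it suffices to show that all projective modules over $R\ls$ and over $R\lp$ are locally trivial. Fix a prime $\p$.

Let $Q$ be a projective $R\ls$-module. By Theorem \ref{thm:local}, for some $a\notin\p$ the module $Q_a$ comes from a projective $R_a[s]$-module. That module is free over $R_\p[s]$ by hypothesis, hence over $R_{a'}[s]$ for some multiple $a'\notin\p$ of $a$. So $Q$ is locally trivial.

Let $P$ be a projective $R\lp$-module. We have just seen that $\widehat P_a$ is free for some $a\notin\p$. By (BL), $P_a$ extends to a projective $R_a[t]$-module. This extension is again free over a neighborhood of $\p$, so $P$ is locally trivial.

The last assertion follows from (K3) and (LP).
\end{proof}

\begin{rem}\label{rem:sharp}
Suppose $R$ is local and \eqref{eqn:completion} is injective. A projective $R[t]$-module $P$ of rank $r$ becomes free over the local ring $R\ps$, and hence over $R\ls$. By injectivity $P[1/t]$ is free, so $P$ is free by (H). Thus, for a regular local ring $R$, the conclusion of Theorem \ref{thm:comparison} is equivalent to the freeness of all projective $R[t]$-modules.
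\end{rem}

\begin{rem}\label{rem:swan}
R.G.~Swan \cite{Swan} constructed a smooth complex algebra $R$ and a projective $R\lp$-module $P$ that is not extended from $R$. Every projective $R\ps$-module is extended from $R$. By Theorem \ref{thm:comparison}, the module $\widehat P$ therefore has no projective extension to $R\ps$.
\end{rem}

\section{Representability and specialization}\label{s:applications}
We now apply Theorem \ref{thm:comparison}. We first deduce homotopy invariance and representability for bundles over $R\ls$. Homotopy invariance is then used in Theorem \ref{thm:specialization} to show that the specialization map is natural. The last subsection treats topological bundles in complex families.

\subsection{Homotopy invariance and representability}
Let $\Gr_r$ be the infinite Grassmannian, and write $[-,-]_{\aone}$ for morphisms in the $\aone$-homotopy category of the base field.

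\begin{cor}\label{cor:rep}
Let $R$ be a regular ring containing a field $k$.
\begin{enumerate}[noitemsep,topsep=1pt]
\item[(i)] The map $\V_r(R\ls)\to\V_r(R[\lambda]\ls)$ is a bijection.
\item[(ii)] If $X=\Spec R$ is smooth over $k$, then $\V_r(R\ls)\cong[X\times\gm,\Gr_r]_{\aone}$.
\end{enumerate}
\end{cor}

\begin{proof}
Theorem \ref{thm:comparison} identifies the map in (i) with $\V_r(R\lp)\to\V_r(R\lp[\lambda])$, which is bijective by (LP). For (ii), use that $\V_r(Y)\cong[Y,\Gr_r]_{\aone}$ for every smooth affine $k$-scheme $Y$ \cite[Theorem 5.2.3]{AHW}, and take $Y=X\times\gm$.
\end{proof}

\begin{rem}
The ring $R[\lambda]\ls$ is the Tate algebra in one variable over $R\ls$. Thus (i) is a Bass--Quillen theorem for the closed unit disc over an affinoid $k\ls$-algebra with a smooth formal model. For general smooth affinoids such invariance fails already for line bundles; see \cite{KST}.
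\end{rem}

\subsection{The specialization map}
Fix a discrete valuation ring $O$ containing a field, with fraction field $K$, residue field $k$ and uniformizer $t$. Let $X=\Spec A$ be a smooth affine $O$-scheme, and put $R=A/tA$. By Cohen's theorem, $\widehat O\cong k\ps$. Since $R$ is smooth over $k$, the projection from the $t$-adic completion $\widehat A$ to $R$ has a section that is a ring homomorphism. Any such section gives an isomorphism $R\ps\cong\widehat A$. We define $\mathrm{sp}$ to be the composite
\begin{equation}\label{eqn:sp}
\V_r(X_K)\longrightarrow\V_r(R\ls)\xleftarrow{\ \cong\ }\V_r(R\lp)\xrightarrow{\,t=1\,}\V_r(X_k).
\end{equation}

\begin{thm}\label{thm:specialization}
The map $\mathrm{sp}$ is independent of the chosen section and is natural for morphisms of smooth affine $O$-schemes. It commutes with direct sums, tensor products and duals. For every vector bundle $E$ on $X$, we have $\mathrm{sp}(E_K)=E_k$.
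\end{thm}

\begin{proof}
Every arrow in \eqref{eqn:sp} is an extension of scalars, so it commutes with the three operations. If $E$ is defined on $X$, its extension to $R\ps$ is isomorphic to $E_k\otimes_RR\ps$. Hence $E_K$ corresponds to $E_k\otimes_RR\lp$, and $\mathrm{sp}(E_K)=E_k$.

Let $X'\to X$ be a morphism, and choose sections for $X$ and $X'$ independently. The morphism induces a continuous homomorphism $\alpha\colon R\ps\to R'\ps$ with $\alpha(t)=t$. Let $\alpha_0\colon R\to R'$ be its reduction modulo $t$. Define a continuous homomorphism
\[
h\colon R\ps\longrightarrow R'[\lambda]\ps
\]
by $h(t)=t$ and $h(x)=\alpha(x)(\lambda t)$ for $x\in R$. At $\lambda=1$ it is $\alpha$, and at $\lambda=0$ it is the coefficientwise extension of $\alpha_0$. By Corollary \ref{cor:rep}(i), these two homomorphisms induce the same map $\V_r(R\ls)\to\V_r(R'\ls)$. The second is compatible with the last two arrows of \eqref{eqn:sp}, which proves naturality. Applying this to the identity of $X$ proves independence of the section.
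\end{proof}

Since $X$ is regular, $K_0(X)\to K_0(X_K)$ is surjective. Hence $\mathrm{sp}$ induces the usual specialization homomorphism on $K_0$. The following statement is not visible in $K_0$.

\begin{cor}
Let $E$ be a vector bundle on $X$. If $E_K$ is a direct sum of bundles of ranks $r_1,\dots,r_m$, then so is $E_k$. The same holds for decompositions as a tensor product.
\end{cor}

\begin{proof}
Apply $\mathrm{sp}$ to the decomposition of $E_K$.
\end{proof}

\subsection{Algebraizability in families}
A topological complex vector bundle on the complex points of a variety is \emph{algebraizable} if it is isomorphic to the topological bundle underlying an algebraic vector bundle.

\begin{thm}\label{thm:algebraizable}
Let $S$ be a smooth connected complex curve, $\pi\colon X\to S$ a smooth affine morphism, and $\mathcal E$ a topological complex vector bundle of rank $r$ on $X(\C)$. If the restriction of $\mathcal E$ to $X_z(\C)$ is algebraizable for uncountably many $z\in S(\C)$, then it is algebraizable for all $z\in S(\C)$.
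\end{thm}

\begin{proof}
Fix $z_0\in S(\C)$. We first produce one algebraic bundle over a punctured neighborhood of $z_0$. By \cite[Corollaire 5.1]{Verdier}, $\pi$ is topologically locally trivial over a dense Zariski open set $S^\circ\subset S$. Choose a countable algebraically closed subfield $k_0\subset\C$ over which $\pi$ and $S^\circ$ are defined. Some $z\in S^\circ(\C)$ at which $\mathcal E$ is algebraizable is not a $k_0$-point. Spread out an algebraic model of $\mathcal E$ on $X_z$ over a finitely generated $k_0$-subalgebra of $\C$, and extend scalars to $\C$. We obtain an irreducible variety $T$ dominating $S^\circ$ and a vector bundle $E$ on $X\times_ST$ that is topologically isomorphic to $\mathcal E$ on one fiber. Since $T(\C)$ is connected and the family is locally trivial, the same is true on every fiber.

Choose an irreducible curve in $T$ dominating $S$. Replace $S$ by its normalization in the function field of this curve, and $z_0$ by a point above it. After shrinking $S$, we may assume that $S$ is affine and that a function $t$ generates the ideal of $z_0$. Write $X_0=\Spec R$ for the fiber over $z_0$. We may also assume that $E$ is a bundle on $X\setminus X_0$ that is topologically isomorphic to $\mathcal E$ on each fiber.

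Points of a smooth affine scheme lift along henselian pairs \cite{Elkik}. Applying this to the identity of $X_0$, we find an affine \'etale neighborhood $V\to X$ of $X_0$ and a retraction $\rho\colon V\to X_0$. The map $q=(\rho,t)\colon V\to X_0\times\aone$ is \'etale along $X_0$, and it identifies the $t$-adic completion of $\mathcal O(V)$ with $R\ps$. By Theorem \ref{thm:comparison}, there is a bundle $P$ on $X_0\times\gm$ that becomes isomorphic to $E$ over $R\ls$. Approximate this isomorphism and its inverse by homomorphisms $u$ and $u'$ over $\mathcal O(V)[1/t]$. If the approximations are close enough, then $\det(u'u)\in1+t\mathcal O(V)$. After inverting this function, we have $q^*P\cong E$ on $V\setminus X_0$.

Choose a finite complex $C\subset X_0(\C)$ whose inclusion is a homotopy equivalence. For a small disc $\Delta$ about $0$, the local homeomorphism $q$ has a continuous section $j\colon C\times\Delta\to V(\C)$ with $j(x,0)=x$. Put $j_\varepsilon=j(-,\varepsilon)$. For small $\varepsilon\neq0$, the image of $j_\varepsilon$ lies over a single point of $S$, so there are topological isomorphisms
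\[
P|_{C\times\{\varepsilon\}}\cong j_\varepsilon^*E\cong j_\varepsilon^*\mathcal E\cong j_0^*\mathcal E=\mathcal E|_C.
\]
Thus $P|_{X_0\times\{\varepsilon\}}$ is an algebraic model of the restriction of $\mathcal E$ to $X_0(\C)$.
\end{proof}

\end{document}
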